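# Teichmüller curves in hyperelliptic components: genus three, and trace fields of degree at least three

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Call two translation surfaces *equivalent* if they lie in one $\mathrm{GL}_2^+(\mathbb R)$-orbit. A *Veech surface* has closed orbit. It is *arithmetic* (equivalent to a square-tiled surface) if its trace field is $\mathbb Q$, and *algebraically primitive* if the trace field has degree equal to the genus $g$. A surface is *primitive* if it is not a translation cover of a surface of lower genus.

**Known results.** Nguyen [N] gave sufficient conditions for a surface in $\mathcal H^{hyp}(4)$ to have dense orbit. Nguyen and Wright [NW] proved that every orbit there is closed or dense. Apisa [A1, A2] proved that in every hyperelliptic component with $g\ge3$, each orbit is closed, dense, or contained in a locus of branched covers.

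It remains to find the primitive Veech surfaces. They form finitely many orbits in each of these components [MW, NW, EFW, A2], but the proofs give no list. Genus two was settled by McMullen [Mc]. In higher genus, lists were known only under the hypothesis of algebraic primitivity:

- for $\mathcal H^{hyp}(2,2)$, by Winsor [W];
- for $\mathcal H^{hyp}(g-1,g-1)$ with $g\ge3$, by Lee [L1];
- for $\mathcal H^{hyp}(2g-2)$ with $g\ge5$, by Lee [L2].

Bainbridge and Möller conjectured that Veech's double heptagon [V] is the only algebraically primitive example in $\mathcal H^{hyp}(4)$ [BM, Example 14.4].

**New results.**

**Theorem A.** *Let $(X,\omega)$ be a Veech surface in $\mathcal H^{hyp}(2g-2)$ or $\mathcal H^{hyp}(g-1,g-1)$ whose trace field has degree at least three. Then it is equivalent to a translation cover of a regular $2\nu$-gon or of a double regular $\nu$-gon. If it is primitive, it is equivalent to the double regular $(2g+1)$-gon, the regular $4g$-gon, or the regular $(4g+2)$-gon.*

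**Theorem B.** *Up to equivalence:*

1. *The only non-arithmetic Veech surfaces in $\mathcal H^{hyp}(4)$ are the double regular heptagon and the regular dodecagon.*
2. *The only non-arithmetic Veech surfaces in $\mathcal H^{hyp}(2,2)$ are the regular $14$-gon and unbranched double covers of Veech surfaces in $\mathcal H(2)$.*

With [NW], this answers the question behind [N] completely.

**Corollary C.** *A surface in $\mathcal H^{hyp}(4)$ has dense orbit if and only if it is not equivalent to a square-tiled surface, the double regular heptagon, or the regular dodecagon.*

Theorem A proves the Bainbridge–Möller conjecture and covers the genera $3$ and $4$ left open in [L2]. In every genus it weakens the hypothesis "degree $g$" to "degree at least $3$". As far as I know, Theorem B gives the first complete lists of non-arithmetic Teichmüller curves in components of genus greater than two. Quadratic trace fields in genus $g\ge4$ are not settled here.

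**Method.** We use differential equations along the Teichmüller curve in place of Diophantine equations at its cusps. Each Galois conjugate of $\omega$ imposes a quadratic equation on the velocities of the branch points. Two conjugates must impose the same equation. This forces a suitable multiple of $\omega^2$ to satisfy the free wave equation, which we solve.

## 2. Planes

Put $n=2g+1$ for $\mathcal H^{hyp}(2g-2)$ and $n=2g+2$ for $\mathcal H^{hyp}(g-1,g-1)$. A surface in the component has the form
$$y^2=f(x),\qquad \omega=dx/y,$$
with $f$ squarefree of degree $n$. The zero set $Z$ of $\omega$ is the fibre over $x=\infty$.

Let $(X,\omega)$ be a Veech surface. Its Teichmüller disc is a holomorphic family $(X_t,\omega_t)$, $t\in\mathbb H$, with $[\omega_t]=\operatorname{Re}\omega+t\operatorname{Im}\omega$ in $H^1(X,Z)$. Thus $\nabla^2\omega=0$, where $\nabla$ is the Gauss–Manin derivative in $t$. The curves form a family over a finite cover $B$ of the Teichmüller curve, with unipotent monodromy at the cusps.

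Let $V_0$ be the span of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. A *plane* is a real rank two sub-variation of Hodge structure $V\ne V_0$ of $H^1(X_t)$ over $B$. For $n$ even, call $V$ *admissible* if the integral of a generator of $V^{1,0}$ between the two points of $Z$ is a constant linear combination of its absolute periods. For $n$ odd, every plane is admissible.

We use two results.

**(Möller [M1, M2].)** If the trace field has degree $r$, the nontrivial Galois conjugates of $V_0$ are $r-1$ distinct planes. The difference of two zeros of $\omega$ is torsion in the corresponding factor of the Jacobian. Hence these planes are admissible.

**(Yu–Zuo [YZ].)** The subbundles $\mathcal F_k=\{h(x)\omega:\deg h<k\}$ give the Harder–Narasimhan filtration of the Hodge bundle on $\overline B$, and
$$\deg \mathcal F_{k+1}/\mathcal F_k=\Big(1-\frac{2k}{n-2}\Big)\deg V_0^{1,0}>0\qquad(0\le k<g).$$

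The idea of comparing this filtration with eigenforms is due to Bainbridge, Habegger and Möller [BHM].

**Lemma 1.** *Each plane $V$ has a degree $d$, with $1\le d\le g-1$, such that the following hold.*

(a) *$V^{1,0}$ is spanned by $P\omega$ with $\deg P=d$, and $x^j\omega\perp V$ for $j<d$. Distinct planes have distinct degrees.*

(b) *Near a generic $t$, one can scale $P$ so that the periods of $P\omega$ span the solutions of an equation $\ddot\pi+b\pi=0$. Moreover $b\not\equiv0$.*

*Proof.* The Hodge bundle is $V^{1,0}\oplus(V^\perp)^{1,0}$, and Harder–Narasimhan filtrations respect direct sums. So for some $d$ we have $\mathcal F_d\subset V^\perp$ and $\mathcal F_{d+1}=\mathcal F_d\oplus V^{1,0}$. Then $V^{1,0}$ is the Hermitian orthogonal complement of $\mathcal F_d$ in $\mathcal F_{d+1}$. Hence $d$ determines $V$, and $d\neq0$.

Since $\deg V^{1,0}>0$, the period map of $V$ is not constant. Scale $P$ so that the Wronskian of two independent periods is constant. This gives the equation.

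If $b=0$, the period map is a Möbius transformation. By equivariance it sends the parabolic fixed points into $\mathbb R\cup\{\infty\}$, so it is an isometry. Then $\deg V^{1,0}=\deg V_0^{1,0}$, contradicting $d\ge1$. ∎

Note that $2d\le n-3$. Let $T_\nu$ be the Chebyshev polynomial, $T_\nu(\cos\theta)=\cos\nu\theta$. Sections 3–6 prove the following.

**Theorem D.** *Suppose there are two distinct admissible planes. Then for $t$ in an open set, $(X_t,\omega_t)$ is, up to scale, a translation cover of*
$$y^2=(1-u)^{\varepsilon_+}(1+u)^{\varepsilon_-}\big(T_\nu(u)-c(t)\big),\qquad du/y. \tag{1}$$
*Here $\varepsilon_\pm\in\{0,1\}$, $\nu\ge5$, and $c(t)$ is not constant. The degree of the cover divides the degrees of both planes.*

## 3. A quadratic relation for the branch points

We work on a small disc of generic values of $t$, which we shrink freely. Let $K$ be its field of meromorphic functions. Dots denote $t$-derivatives at fixed $x$. Put $\psi=1/y$, let $e_1,\dots,e_n$ be the roots of $f$, and put $v_a=\dot e_a$.

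For $P$ as in Lemma 1(b), define
$$\Phi_P=\int_{e_1}^{(x,y)}P\omega,\qquad F_P=\ddot\Phi_P+b\Phi_P .$$
This is the classical construction of Fuchs and Manin. The function $F_P$ is single-valued and odd under the hyperelliptic involution. For $P=1$ and $b=0$, write $\Phi$ and $F$.

**Lemma 2.** *If $V$ is admissible, then $F_P-PF=C\psi$ with $C\in K[x]$ of degree at most $d+1$, and*
$$P'(e_a)v_a^2+2\dot P(e_a)v_a+C(e_a)=0\quad\text{for all }a. \tag{2}$$

*Proof.* The values of $\Phi_P$ at the Weierstrass points are half-periods, so they solve $\ddot\pi+b\pi=0$. By admissibility, so do its values on $Z$. After subtracting these values, $\Phi_P$ is $(x-e_a)^{1/2}$ times a holomorphic function near $e_a$, and is $O(x^{d+1-n/2})$ at infinity.

Hence $F_P/\psi$ is a rational function of $x$ which is $O(x^{d+1})$ at infinity. Its only finite polar parts are
$$-\frac{P(e_a)v_a^2}{2(x-e_a)}.$$
These cancel in $(F_P-PF)/\psi$, which proves the first claim. Differentiating it in $x$ gives
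$$P'F=2\dot P\dot\psi-C\psi_x+(\ddot P+bP-C')\psi .$$
Divide by $\psi$ and take the residue at $e_a$ to obtain (2). ∎

Let $\zeta,\zeta'$ be odd meromorphic forms with poles only at Weierstrass points and on $Z$, and suppose $\zeta$ has no residues. Set
$$\langle\zeta,\zeta'\rangle=-\tfrac12\sum\operatorname{Res}\Big(\Big(\int\zeta\Big)\zeta'\Big).$$
On $Z$ we take the primitive whose expansion in $x$ has no constant term. Up to a universal constant, this is the cup product when $\zeta'$ has no residues. For $\zeta=\omega$ it is the duality pairing of $H^1(X,Z)$ with $H^1(X\setminus Z)$. Both pairings are flat.

For a polynomial $h$, put
$$[h]_k=\sum_a\frac{h(e_a)v_a^k}{f'(e_a)}.$$
If $h\in\mathbb C[x]$, then $\nabla(h\omega)$ and $\nabla^2(h\omega)$ are represented by $h\dot\psi\,dx$ and $-h'F\,dx$. Suppose $A\omega$ has no residues and $\deg A+\deg h\le n-3$. Then $Z$ contributes nothing to the following pairings, and the residues at the $e_a$ give
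$$\langle A\omega,h\omega\rangle=0,\quad \langle A\omega,\nabla(h\omega)\rangle=-[Ah]_1,\quad \langle A\omega,\nabla^2(h\omega)\rangle=-[Ah']_2. \tag{3}$$
If instead $\deg A+\deg h=n-2$ and $h\omega$ is holomorphic, the residue on $Z$ gives $\langle A\omega,h\omega\rangle\neq0$.

Define $\mu(h)=\langle\nabla\omega,h\omega\rangle$. By (3), $\mu(h)=[h]_1$ when $\deg h\le n-3$. Since $V^\perp$ is flat, Lemma 1 gives
$$\mu(Ph)=0\quad(\deg h<d),\qquad \mu(P^2)=-\langle P\omega,\nabla(P\omega)\rangle\ne0. \tag{4}$$
Thus $P$ is an orthogonal polynomial. Orthogonality at the cusps is used in [L2].

Let $A^{[k]}$ be the polynomial of degree less than $n$ with values $A(e_a)v_a^k$ at the $e_a$. Then
$$A^{[k]}/f=\sum_{j\ge0}[Ax^j]_k\,x^{-j-1}.$$

**Lemma 3.** *Let $V$ be a plane of degree $d$. Call $(q_0,q_1,q_2)\in K[x]^3$ a relation if $\deg q_i\le d-1+i$ and $q_0(e_a)v_a^2+q_1(e_a)v_a+q_2(e_a)=0$ for all $a$. Every relation satisfies*
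$$q_0P^{[2]}+q_1P^{[1]}+q_2P=0,$$
*and any two relations are proportional over $K(x)$.*

*Proof.* Represent a class in $V\otimes\mathbb C$ by $A\omega$ with $\deg A\le n-2$. It is orthogonal to $x^j\omega$ for $j<d$, so $\deg A\le n-2-d$.

It is also orthogonal to the derivatives of these forms. By (3), $[Ax^j]_k=0$ for $j\le d-k$ and $k=1,2$. Hence
$$\deg A^{[k]}\le n-2-d+k.$$
So $q_0A^{[2]}+q_1A^{[1]}+q_2A$ has degree less than $n$. It vanishes at every $e_a$, so it is zero.

Apply this to $P$, and to an $A$ with $\langle A\omega,P\omega\rangle\ne0$. Such an $A$ has degree exactly $n-2-d$. By (4), $P^{[1]}$ has degree exactly $n-1-d$. Therefore
$$\deg(AP^{[1]})=2n-3-2d\ge n>\deg(PA^{[1]}).$$
So the two linear equations on $(q_0,q_1,q_2)$ are independent. ∎

## 4. A common coordinate

Take two admissible planes, of degrees $d_1<d_2$, with data $P_i,b_i,C_i$. By Lemmas 2 and 3, the functions
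$$w=-\dot P_i/P_i',\qquad s=C_i/P_i'$$
do not depend on $i$. So the derivation $D=\partial_t+w\partial_x$ of $K(x)$ kills both $P_i$.

**Lemma 4.** *The kernel of $D$ is $\mathbb C(G)$ for some $G\in K[x]$, and $P_i=U_i(G)$ with $U_i\in\mathbb C[u]$.*

*Proof.* The derivation $D$ acts on $K(P_1)$ by differentiating coefficients. Applying $D$ to the minimal polynomial over $K(P_1)$ of an element of the kernel shows that its coefficients lie in $\mathbb C(P_1)$. So the kernel has degree at most $d_1$ over $\mathbb C(P_1)$. Shrink the disc until this degree is maximal. Further shrinking then does not change the kernel.

Evaluation at a generic $t_0$ embeds the kernel in $\mathbb C(x)$. By Lüroth's theorem the kernel is $\mathbb C(G)$, and we may assume $G(\infty,t_0)=\infty$. Since $P_i=U_i(G)$ is a polynomial in $x$, the rational function $U_i$ has no finite poles. Finally, $G$ is integral over $K[x]$, so it is a polynomial. ∎

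Put $m=\deg G$ and $k_i=\deg U_i$. Then $1\le k_1<k_2$ and
$$4m\le 2k_2m=2d_2\le n-3. \tag{5}$$

Use $u=G(x,t)$ and $t$ as coordinates, so that $D$ is the $t$-derivative at fixed $u$. Put
$$\varphi=\Phi_u=\psi/G',\qquad \Delta=G'^2(w^2-s)=\dot G^2-sG'^2 .$$
Lemma 2 gives
$$(D^2+b_i)\Phi_{P_i}-U_iD^2\Phi=(C_i+2w\dot P_i+w^2P_i')\psi=-\Delta U_i'\varphi .$$
Differentiating in $u$, we find
$$D^2\Phi=(\Delta\varphi)_u-\Gamma\varphi, \tag{6}$$
where $\Gamma=-(\Delta U_i''+b_iU_i)/U_i'$. Equation (6) shows that $\Gamma$ does not depend on $i$. Thus
$$LU_i=-b_iU_i\quad(i=1,2),\qquad L=\Delta\partial_u^2+\Gamma\partial_u . \tag{7}$$

The determinant $U_1'U_2''-U_2'U_1''$ is nonzero, of degree $k_1+k_2-3$. Solving (7) shows that $\Delta,\Gamma\in K(u)$, with $\Delta=O(u^2)$ and $\Gamma=O(u)$ at infinity. By the definitions and Lemma 3,
$$\Delta U_i'=\dot G^2U_i'-C_iG',\qquad \Delta U_i=G'^2\big(w^2P_i-2wP_i^{[1]}+P_i^{[2]}\big). \tag{8}$$
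In particular, $\Delta U_i'$ is a polynomial in $u$.

For $h\in\mathbb C[u]$, equation (6) gives
$$D^2(h\varphi)=(h\,D^2\Phi-\Delta h'\varphi)_u+(Lh)\varphi. \tag{9}$$
If $Lh$ is a polynomial, it follows that $\nabla^2(h\omega)=(Lh)\omega$ in $H^1(X\setminus Z)$. Put $\lambda(h)=\langle\omega,h\omega\rangle$. Since $\nabla^2\omega=0$,
$$\tfrac{d^2}{dt^2}\lambda(h)=2\tfrac{d}{dt}\mu(h)+\lambda(Lh),\qquad \tfrac{d^2}{dt^2}\mu(h)=\mu(Lh). \tag{10}$$
If also $\deg h\le2k_2$, then $\lambda(h)=\lambda(Lh)=0$ by (3) and (5). In that case
$$\mu(h)\text{ is constant and }\mu(Lh)=0. \tag{11}$$

**Lemma 5.** *We have $\Delta=b_1q$ and $\Gamma=b_1\ell$ with $q,\ell\in\mathbb C(u)$.*

*Proof.* If $h'=U_1'g_1+U_2'g_2$ with polynomials $g_i$, then
$$Lh=\sum_i(\Delta U_i'g_i'-b_iU_ig_i),$$
which is a polynomial. Choose $g_1'=u^{k_2-k_1}U_2'$ and $g_2'=-u^{k_2-k_1}U_1'$. Then $Lh=-b_1U_1g_1-b_2U_2g_2$.

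The polynomials $h$, $U_1g_1$ and $U_2g_2$ have degree at most $2k_2$, and their derivatives lie in the ideal $(U_1',U_2')$. So (11) applies to all three. It gives
$$b_1\mu(U_1g_1)+b_2\mu(U_2g_2)=0,$$
with both values of $\mu$ constant. The second is nonzero by (4), because $\deg g_2=k_2$. Hence $b_2/b_1$ is constant. Now solve (7). ∎

## 5. The wave equation

Consider a point of $X\setminus Z$ at which $u$ has value $u_0(t)$ and ramification index $r$. Put $z=u-u_0(t)$. Since $\omega$ does not vanish there,
$$\Phi=c_0(t)+c_1(t)z^{1/r}+\cdots,\qquad c_1\ne0 .$$
If $r\ge2$ and $u_0$ is not constant, the most singular terms of (6) give
$$\dot u_0^2=\Delta(u_0). \tag{12}$$
In particular $q\ne0$. Otherwise all critical values of $u$ would be constant, and so would the curve $X_t$.

**Lemma 6.** *Suppose $u_0$ is constant.*

(a) *If $q(u_0)=0$, then $\ell$ is regular at $u_0$. If also $r=2$, then $\ell(u_0)=q'(u_0)/2$.*

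(b) *If $q$ has order $-p\le0$ at $u_0$, then $r=1$ and $q'-\ell=O(z^{-p})$.*

(c) *The orders $p$ of the finite poles of $q$ satisfy $\sum(2p+2)\le2k_2-4$.*

*Proof.* Here $D^2\Phi$ is bounded, so (6) gives
$$q'-\ell=-q\varphi_u/\varphi+O(z^{1-1/r}).$$
We have $\varphi_u/\varphi=(1/r-1+o(1))/z$, and this quotient is bounded if $r=1$. Part (a) follows.

In case (b) we obtain $\ell=(1/r-1-p+o(1))\,q/z$. Let $x_0(t)$ be the $x$-coordinate of the point. Since $u_0$ is constant, $w=-\dot G/G'$ is regular at $x_0$, with value $\dot x_0$. By (8), $\Delta U_i$ is regular there. It vanishes if $r\ge2$, because then either $G'(x_0)=0$, or $x_0=e_a$ and $w(x_0)=v_a$.

Hence $U_i(u_0)=0$ whenever $p\ge1$ or $r\ge2$. The leading term of (7) then shows that $U_i$ has order $p+2-1/r$. This is an integer, so $r=1$. This proves (b).

At a pole of $q$, both $U_i$ therefore have order $p+1$. So $Y=U_1U_2'-U_2U_1'$ has order $o\ge2p+2$. By (7), $qY'+\ell Y$ is a constant multiple of $U_1U_2$. Its order is exactly $o-p-1$, so $o\ge3(p+1)$. Thus
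$$\sum3(p+1)\le\deg Y\le2k_2-2.$$
If $q$ has a finite pole, then $\sum(p+1)\ge2$ and (c) follows. If not, (c) holds because $k_2\ge2$. ∎

Introduce local coordinates $\tau,\theta$ by $\dot\tau^2=b_1$ and $d\theta=du/\sqrt q$. Put $\alpha=\ddot\tau/\dot\tau^2$ and $\beta=(\ell-q'/2)/\sqrt q$. Equation (6) becomes
$$\Phi_{\tau\tau}+\alpha\Phi_\tau=\Phi_{\theta\theta}-\beta\Phi_\theta. \tag{13}$$
Let $\xi=\tau+\theta$, $\eta=\tau-\theta$ and $\Box=\partial_\tau^2-\partial_\theta^2=4\partial_\xi\partial_\eta$. Define
$$\chi=\Phi_\theta\exp\Big(\tfrac12\int\alpha\,d\tau-\tfrac12\int\beta\,d\theta\Big).$$
Differentiating (13) in $\theta$ gives
$$\Box\chi=\Omega\chi,\qquad \Omega=W_1(\tau)-W_2(\theta), \tag{14}$$
where $W_1=\alpha^2/4+\alpha_\tau/2$ and $W_2=\beta^2/4+\beta_\theta/2$.

**Proposition 7.** *We have $\Box(\chi^2)=0$, and $q,\ell$ are polynomials.*

*Proof.* Let $N=\varphi^2=1/(fG'^2)$. Up to the square of the exponential factor in $\chi$, the function $\Box(\chi^2)$ equals
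$$\mathcal E=q(\partial_\tau+\alpha)^2N-(q\partial_u+q'-\ell)\big(q\partial_u+\tfrac32q'-\ell\big)N .$$
This is a rational function of $x$. At infinity it is $O(u^2N)=O(x^{2-n})$. We show that it has fewer than $n-2$ poles.

Let $x_0(t)$ be a possible pole, let $j$ be the local degree of $G$ there, and put $u_0=G(x_0)$. Then $r=2j$ if $f(x_0)=0$, and $r=j$ otherwise.

*Case 1: $u_0$ is not constant.* We may assume $r\ge2$. By (12), after changing the sign of $\theta$ if necessary, the point moves along a line $\xi=\xi_0$. Expand
$$\chi=\sum_{i\ge1}a_i(\eta)(\xi-\xi_0)^{i/r-1}.$$
Equation (14) forces $a_i$ to be constant for $i<r$. So $\chi$ is a function of $\xi$ plus a bounded Puiseux series, and
$$\Box(\chi^2)=O\big((\xi-\xi_0)^{1/r-2}\big).$$
Thus $\mathcal E$ has a pole of order at most $2j-1$.

If $j=1$, then $r=2$ and only odd $i$ occur. In that case $\chi^2-a_1^2/(\xi-\xi_0)$ is holomorphic, so $\mathcal E$ has no pole.

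*Case 2: $u_0$ is constant and $q(u_0)=0$.* The operators in $\mathcal E$ do not raise the pole order of $N$, which is at most $2j-1$. If $j=1$ and $N$ has a pole, then $r=2$. By Lemma 6(a), both $qN$ and $(q\partial_u+\frac32q'-\ell)N$ are then regular. So again there is no pole when $j=1$.

*Case 3: $u_0$ is constant and $q$ has order $-p\le0$.* By Lemma 6(b), $N$ is regular and nonzero. If $p=0$, there is no pole. If $p\ge1$, the leading term of $\mathcal E$ is $-qq''N/2$, a pole of order exactly $2p+2$.

For $j\ge2$ we have $2j-1\le3(j-1)$, and $\sum(j-1)=m-1$. By Lemma 6(c) and (5), the number of poles is at most
$$3(m-1)+(2k_2-4)m<n-2 .$$
Hence $\mathcal E=0$. By Case 3, $q$ has no finite poles. By Lemma 6, neither does $\ell$. ∎

## 6. Proof of Theorem D

**Step 1: $q$ has two distinct roots.** We know $\deg q\le2$ and $\deg\ell\le1$.

Suppose $\deg q\le1$. If $\deg\ell=1$, the term $\ell^2N$ dominates $\mathcal E$ at infinity, which is impossible. So $\ell$ is constant and $L$ lowers degrees. This contradicts $b_1\neq0$.

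Suppose $q$ has a double root, placed at $u=0$. If $\ell(0)\ne0$, then $\ell^2N$ dominates $\mathcal E$ over $u=0$. So $\ell(0)=0$, and up to a common factor $Lu^j=j(j-j_0)u^j$ for some $j_0$. By (11), $\mu(u^j)=0$ for $0<j\le2k_2$ with $j\ne j_0$.

Since $b_i\ne0$, up to scale $U_i=u^{k_i}+c_iu^{j_0-k_i}$. Here $c_i=0$ unless $j_0-k_i$ is an integer strictly between $0$ and $k_i$. If $c_i\ne0$, then (4) gives $\mu(u^{j_0})=\mu(U_iu^{j_0-k_i})=0$, and hence $\mu(U_i^2)=0$. This contradicts (4), so $c_i=0$. Now $\mu(U_i^2)\neq0$ forces $j_0=2k_i$ for both $i$, which is impossible.

After a constant affine change of $u$ and a rescaling of $\tau$, we may take $q=1-u^2$ and $u=\cos\theta$. Since $\ell$ is linear, there are constants $\varepsilon_\pm$ with
$$e^{\int\beta\,d\theta}=(1-u)^{1-\varepsilon_+}(1+u)^{1-\varepsilon_-},\qquad \chi^2=c_*(\tau)(1-u)^{\varepsilon_+}(1+u)^{\varepsilon_-}\varphi^2. \tag{15}$$

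**Step 2: $\varepsilon_\pm\in\{0,\frac12,1\}$.** At a point over $u=1$ with ramification index $r$, the function $\chi^2$ has leading exponent $\kappa=2\varepsilon_++4/r-4$ in $\theta$. The wave equation forces $\kappa\in\{0,1\}$.

If $r=1$, this gives $\varepsilon_+\in\{0,\frac12\}$. If $r\ge2$, the leading term of (13) gives $2/r-1=2(1-\varepsilon_+)$. Then $\kappa=2/r-1$, so $r=2$ and $\varepsilon_+=1$.

The same argument applies at $u=-1$. Moreover, $\chi^2$ vanishes over $u=\pm1$ exactly when $\varepsilon_\pm=\frac12$.

Put $\nu=(n-2)/m+2-\varepsilon_+-\varepsilon_-$. By (5), $\nu>4$. As $\operatorname{Im}\theta\to\pm\infty$, each branch of $\chi^2$ is $e^{\pm i\nu\theta}$ times a power series in $e^{\pm i\theta/m}$ with nonzero constant term.

**Step 3: Liouville's equation.** Since $G'$ has only $m-1$ roots, $G^2-1$ has a simple root. Replacing $u$ by $-u$ if necessary, assume it lies over $u=1$.

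On this sheet, $\chi^2$ is holomorphic at $\theta=0$ and is even or odd in $\theta$. By the wave equation,
$$\chi^2=M(\xi)\pm M(\eta)$$
for a nonconstant function $M$. Equation (14) gives $\Omega=\mp M'(\xi)M'(\eta)/\chi^4\neq0$. Direct differentiation gives the classical identities
$$\Box\log\Omega=-8\Omega,\qquad \{M,\xi\}=(\log\Omega)_{\xi\xi}-\tfrac12(\log\Omega)_\xi^2, \tag{16}$$
where $\{M,\xi\}$ is the Schwarzian derivative.

We claim that $W_1$ or $W_2$ is constant. Suppose neither is. Let $c_0(\tau)e^{i\nu\theta}$ be the leading term of $\chi^2$ as $\operatorname{Im}\theta\to+\infty$. Then $c_0''=-\nu^2c_0$, and (14) gives
$$W:=W_1-W_2(i\infty)=-\frac{c_0'^2+\nu^2c_0^2}{4c_0^2}.$$
As $W$ is not constant, it equals $-\nu^2/\big(4\sin^2\nu(\tau-\tau_0)\big)$.

As a function of $u$, $W_2$ is rational, bounded at infinity, and has at most simple poles at $\pm1$. So $\Omega=W-\epsilon e^{ik\theta}+\cdots$ with $\epsilon\ne0$ and $k\in\{1,2\}$. The coefficient of $e^{ik\theta}$ in the first equation of (16) gives
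$$(1/W)''+k^2/W=-8 .$$
This forces $k=2\nu$, contradicting $\nu>4$. The claim follows.

**Step 4: conclusion.** By (16) and the claim, $\{M,\xi\}$ depends on only one of $\tau,\theta$. It is also a function of $\xi$, so it is constant. Hence $M$ is a Möbius function of $\xi$ or of $e^{i\delta\xi}$ for some $\delta$.

Since $\chi^2$ decays exponentially as $\operatorname{Im}\theta\to\pm\infty$, we are in the second case, and we may take $\operatorname{Re}\delta>0$. Then $\chi^2$ is a rational function of $e^{i\delta\theta}$ of degree at most two, which vanishes at $0$ and $\infty$. Both zeros are simple, so $\delta=\nu$.

The limits of $M$ at $\pm i\infty$ are distinct. So the sign in Step 3 is $+$, and the two limits are opposite. Thus $M$ is a multiple of $\cot\big(\nu(\xi-\tau_0)/2\big)$, and
$$\chi^2=\text{const}\cdot\frac{\sin\nu(\tau-\tau_0)}{\cos\nu\theta-\cos\nu(\tau-\tau_0)} .$$

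This does not vanish at $\theta=0$ or $\theta=\pi$, so $\varepsilon_\pm\in\{0,1\}$. By (15), $\cos\nu\theta$ therefore lies in $K(x)$. It is killed by $D$, so by Lemma 4 it is a rational function of $u=\cos\theta$. Hence $\nu$ is an integer and $\cos\nu\theta=T_\nu(u)$.

Now (15) says that $u$ and a suitable multiple of $du/\omega$ satisfy (1), with $c(t)=\cos\nu(\tau-\tau_0)$. They define the required cover, of degree $m$. ∎

## 7. Proofs of Theorems A and B(1)

We first identify the surfaces (1).

If $\varepsilon_+=\varepsilon_-=1$, the identity $(1-u^2)T_\nu'^2=\nu^2(1-T_\nu^2)$ shows that $du/y$ is pulled back from the elliptic curve $y^2=(1-T^2)(T-c)$. Then $X$ is arithmetic.

In the other cases, the cover is branched only over the zeros of $du/y$. The periods of the targets are rational combinations of those of $\omega_t$, so the targets lie in one orbit. They are Veech surfaces by [GJ]. Their Teichmüller curve is closed and algebraic. It therefore contains the whole family (1), together with its rescaled limit as $c\to\infty$:
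$$y^2=u^\nu-1\qquad\text{or}\qquad y^2=u(u^\nu-1).$$
With the form $du/y$, these are the double regular $\nu$-gon and the regular $2\nu$-gon.

*Theorem A.* Möller's results give two admissible planes, so Theorem D applies. The list of primitive surfaces follows by comparing genera, since for even $\nu$ the double $\nu$-gon covers the regular $\nu$-gon. ∎

*Theorem B(1).* Let $V$ be a nontrivial Galois conjugate of $V_0$. In genus three, $(V_0\oplus V)^\perp$ is a second plane. Both are admissible because $n=7$ is odd. Their degrees are $1$ and $2$, so the cover in Theorem D has degree one, and $\nu+\varepsilon_++\varepsilon_-=7$. The non-arithmetic cases are $\nu=7$, the double heptagon, and $\nu=6$, the dodecagon. Both are Veech surfaces [V]. ∎

## 8. Proof of Theorem B(2)

Let $n=8$ and let the surface be non-arithmetic. As above, $H^1=V_0\oplus E\oplus V$, where $E$ and $V$ are planes of degrees $1$ and $2$. One of them might now fail to be admissible.

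Scale $\omega$ so that the nonzero constant $\mu(1)$ equals $1$. Let $u\omega$ generate $E^{1,0}$, with $\mu(u^2)=1$, and use $u$ as the hyperelliptic coordinate. The proof of Lemma 2 applies to $E$. It gives $v_a^2=\Delta(e_a)$ and equations (6), (9), (10), with $\Delta=-C$ and $\Gamma=-bu$. The only change is that if $E$ is not admissible, the function $F_P$ for $E$ has a nonzero limit on $Z$, so $\deg\Delta=4$.

In any affine coordinate $x$, equation (3) gives
$$2\tfrac{d}{dt}\mu(h)=[h']_2\qquad(h\in\mathbb C[x],\ \deg h\le5). \tag{17}$$
In the coordinate $u$, the right side is $[h'\Delta]_0$. So $\sigma_0=\mu(u^3)$ is constant, and the monic generator for $V$ is $P=u^2-\sigma_0u-1$.

**Suppose $E$ is admissible.** Then $(LP)\omega=\nabla^2(P\omega)$ is a holomorphic class in $V$, so $LP=-b'P$ for some $b'\in K$. By (9) and oddness,
$$(D^2+b')\Phi_P=PF-\Delta P'\psi.$$
The right side vanishes on $Z$, so $V$ is admissible. Theorem D now gives the regular $14$-gon or the double octagon. The latter double covers the regular octagon in $\mathcal H(2)$.

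**From now on, suppose $E$ is not admissible.** Then $V$ is the Galois conjugate of $V_0$ and is admissible. We show that $f(u)$ is even. Numerical subscripts on $f,R,S,\Delta$ denote coefficients.

**Step 1: an auxiliary polynomial.** In any affine coordinate, take $P$ monic and put
$$\gamma=\mu(P^2),\qquad R=P^{[1]},\qquad S=P^{[2]},\qquad H=(R^2-PS)/f .$$
Then $H$ is a polynomial and $R_5=\gamma f_8$. Lemmas 2 and 3, applied to $P/\sqrt\gamma$, give
$$P'S+\big(2\dot P-(\dot\gamma/\gamma)P\big)R+CP=0,\qquad\deg C\le3 .$$
Hence $S_6=\dot\gamma f_8/2$.

In the coordinate $u$ we have $S=\Delta P$, so
$$\dot\gamma=2\Delta_4/f_8\neq0,\qquad (\dot\gamma/\gamma)R=P'\Delta+C. \tag{18}$$
The form $(Lu^2)\omega=\nabla^2(u^2\omega)$ has no residues, so $\Delta\psi$ has no $u^{-1}$ term at infinity. Together with (18), this gives
$$H=\gamma^2f_8P+H_0(t). \tag{19}$$
Under $x=\rho(t)u$, the quantities $H,\gamma,P,f_8$ are multiplied by $\rho^4,\rho^4,\rho^2,\rho^{-6}$. So (19) holds in these coordinates too.

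Near an arbitrary $t_0\in\mathbb H$, choose $x$ so that $f$ is holomorphic in $t$, squarefree of degree $8$, and $\mu(x)=0$. Then
$$P=x^2-\sigma x-p,\qquad p=\mu(x^2),\qquad x=\sqrt p\,u,\qquad\sigma=\sigma_0\sqrt p,$$
with $p$ and $\sigma$ holomorphic. The coefficients of $x^9$ and $x^8$ in $R^2-PS=fH$ give $R_4=O(\gamma)$ and
$$H_0=-\dot\gamma/2+O(\gamma). \tag{20}$$
Put $v=1^{[1]}$ and $T=x-\sigma$. Interpolation and (17) give $R=Pv-fT$ and $S=P\cdot1^{[2]}-\dot pf$. Hence
$$H=fT^2-2vTP+\dot pP+JP^2, \tag{21}$$
where $J$ is a polynomial with holomorphic coefficients.

The functions $p$ and $\gamma$ represent the Kodaira–Spencer maps of $E$ and $V$. They extend across the cusps, where the stable fibres have the form $y^2=f(x)$ with some double roots. Such a map vanishes at a cusp exactly when the local monodromy is trivial, or equivalently when the limiting form has no poles.

As $V$ is conjugate to $V_0$, $\gamma$ does not vanish at any cusp. As $\deg V^{1,0}<\deg V_0^{1,0}$, it vanishes somewhere in $B$.

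**Step 2: $\sigma_0=0$.** Suppose not. Then $\rho=\sqrt p=\sigma/\sigma_0$ is holomorphic. Let $t_0$ be a zero of $\rho$. By (21),
$$H(\rho u)=\rho^2(u-\sigma_0)^2f(\rho u)+2\rho^3(u^2-\sigma_0u-1)\big(\dot\rho-v(0)(u-\sigma_0)\big)+O(\rho^4).$$
By (19), the $u$-derivative vanishes at $u=\sigma_0/2$. So $f(0)=O(\rho)$, and some root satisfies $e_a=O(\rho)$. The coefficient of $u^3$ also vanishes, so at $t_0$ we have $\dot e_a=v(0)=f'(0)/2\ne0$. Hence $\rho$ has a simple zero.

Moreover $H(\rho u)=O(\rho^3)$. By (19) and (20), $\gamma$ vanishes to order at least $4$ at $t_0$. Thus the function $\gamma/p^2$ has no poles on $B$.

It has none at the cusps either. If $p$ vanished at a cusp, then $x\omega$, and hence $P\omega=x^2\omega$, would have no poles there, which is false for $V$. So $\gamma/p^2$ is constant. But it is the value of $\gamma$ in the coordinate $u$, contradicting (18).

**Step 3: $f_7=0$.** Put $c=-f_7/(2f_8)$. In the coordinate $u$, the absence of residues gives $\Delta_3=-c\Delta_4$. Then (18) gives $R_4=-cR_5$. Expanding $R/f$, we find $\mu(u^5)=c\gamma$. By (17),
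$$\tfrac{d}{dt}(c\gamma)=\tfrac52[u^4\Delta]_0=\tfrac54c\dot\gamma .$$
So $c^4/\gamma$ is constant. This ratio is unchanged by rescaling the coordinate.

Suppose it is nonzero. Work in the coordinate $x$ near a zero $t_0$ of $\gamma$. That zero has order at least $4$, so $H=O((t-t_0)^3)$ by (19) and (20).

- If $p(t_0)\ne0$, put $\rho=\sqrt p$. Equation (21) gives $f(\rho)=O((t-t_0)^3)$. So at $t_0$ the point $\rho$ is a root of $f$ and $v(\rho)=\dot\rho$. Then (21) gives $H'(\rho)=\rho^2f'(\rho)\neq0$ at $t_0$, a contradiction.
- If $p(t_0)=0$, then $H(0)=p^2J(0)-p\dot p$ forces $\dot p(t_0)=0$. The identity $0=H'(0)=2pv(0)+p^2J'(0)$ forces $v(0)=0$ at $t_0$. Now (21) at $t_0$ shows that $x^2$ divides $f$, a contradiction.

**Step 4: $f$ is even.** Return to the coordinate $u$. We have $\Delta_3=0$ and $\mu(u)=\mu(u^3)=\mu(u^5)=0$. By (10), $0=\mu(Lu^3)=6\Delta_1$. So $\Delta$ is even.

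For odd $j\ge3$, the polynomial $Lu^j$ is therefore odd, of degree exactly $j+2$. Induction using (10) gives $\mu(u^j)=\lambda(u^j)=0$ for all odd $j$.

Normalise $\Phi$ to vanish at a point of $Z$. Then $\lambda(u^j)$ is a fixed nonzero multiple of the coefficient of $u^{-j-1}$ in $\Phi\Phi_u$. Hence $\Phi^2$ is even, and so is $f=\Phi_u^{-2}$.

Write $f(u)=f_*(u^2)$. The map $(u,y)\mapsto(u^2,uy)$ is an unbranched double cover of the genus two curve $Y^2=Uf_*(U)$. The form $\omega$ is the pullback of $dU/(2Y)$, which has a double zero. The target is a Veech surface by [GJ]. ∎
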